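# Quantum Indistinguishability Obfuscation without Oracles via Complete Circuit Equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum circuit that is sent to a server or a customer exposes its design. Quantum indistinguishability obfuscation (QiO) would protect it, but existing general-purpose schemes rely on ideal oracles or on uninstantiated assumptions about quantum circuits. We construct QiO in the plain model for all polynomial-size circuits that implement a unitary or a classical function. We assume classical indistinguishability obfuscation and learning with errors, both subexponentially secure against quantum adversaries. The obfuscator and its output are classical. The proof has two parts. First, any two equivalent circuits are joined by a chain of incremental changes in which every intermediate circuit has polynomial size. Second, each change is hidden by a classical obfuscation of the circuit's path structure. As a consequence, we obtain witness encryption for QMA with classical ciphertexts.

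## 1 Introduction

Quantum programs are often run on hardware that their authors do not control. Whoever runs such a program sees its gates, and with them any secret built into its design. Obfuscation aims to keep the program usable while hiding how it works.

For classical circuits, virtual black-box obfuscation is impossible in general [2]. Indistinguishability obfuscation (iO) asks only that equivalent circuits have indistinguishable obfuscations, and this already yields much of cryptography [3]. Alagic and Fefferman [4] formulated the quantum analogues.

Table 1 summarizes the constructions since then. Those based on classical iO alone handle circuits with few non-Clifford gates or layers. General circuits have been treated relative to oracles, or under local-mixing assumptions that have no instantiation. Bartusek, Kitagawa, Nishimaki and Yamakawa [8] asked whether classical iO gives iO for pseudo-deterministic quantum circuits. Recent work still lists plain-model QiO, and even witness encryption for QMA, as open [14, 15].

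**Table 1. Related research on quantum obfuscation.**

| Reference | Circuits | Program | Model |
|---|---|---|---|
| [5], [6] | Logarithmic $T$-count; $T$-depth one | Quantum | Plain |
| [7] | Null circuits | Classical | Instantiated with an oracle |
| [8], [9], [10] | Classical functions | Quantum | Classical or quantum oracle |
| [1] | Classical functions, short chains of changes | Quantum | Quantum random oracle |
| [11] | Classical functions | Classical | Classical oracle |
| [12] | Unitaries; channels | Quantum | Classical oracle |
| [13] | Channels | Classical | Classical oracle |
| [14] | Unitaries | Classical | Plain, uninstantiated assumptions |
| **This work** | **Unitaries and classical functions** | **Classical** | **Plain, subexponential iO and LWE** |

Our starting point is the proposal of Zhang, Shang, Zhang, Zhang, Du and Guo [1], which follows the classical approach of Jain and Jin [16]. They consider circuits joined by polynomially many replacements of small equivalent subpaths, and they argue security with an oracle built from Haar-random unitaries. We keep the idea of incremental change, but remove both the oracle and the requirement that a short chain exist. No result of [1] is used in our proofs.

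The contributions are as follows.

1. **Complete incremental equivalence.** Six rules connect any two equivalent circuits, scaled by $1/2$, through circuits of polynomial size (Theorem 2). This result is unconditional. The chain may be exponentially long.
2. **Hiding each change without an oracle.** The rules reduce to two moves. One is hidden by puncturing. The other routes a qubit around two cancelling Hadamard gates, and it is hidden by switching a claw-free function to an injective one.
3. **Plain-model QiO.** We obtain QiO for unitaries (Theorem 1), QiO for pseudo-deterministic circuits (Corollary 1), and witness encryption for QMA (Corollary 2). With subexponential security and learning with errors (LWE), this answers the question of [8].

Several ingredients come from earlier work. Path-sum rewriting is due to Amy [17]. Complete equational theories are known [18, 19, 20], and our rules resemble theirs; what we need in addition is the bound on intermediate size. Cancelling masks between consecutive steps go back to Kilian [21] and appear in local mixing [22]. Our masks are related to the coset codes of [9]. Shmueli and Zhandry [23] used pseudorandomly chosen cosets, output swapping, and reductions to claw-free functions under iO. The switch between claw-free and injective functions is Mahadev's [24].

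The security loss of our reduction is exponential, whereas [1] aims at polynomial loss. Section 5 lists this and the other limitations.

## 2 Preliminaries

### 2.1 Quantum Circuits

Put $\omega=e^{i\pi/4}$ and $S=\mathrm{diag}(1,i)$. Products act from right to left. Predicates and maps on strings are given by classical circuits, and partial injections come with circuits for their inverses.

For a predicate $p$, let $\operatorname{supp}p$ be the set of strings satisfying it, and let $[p]$ be the projector onto them. If $p$ does not read qubit $j$, then $H_j^p$ applies $H$ to that qubit on $\operatorname{supp}p$ and is the identity elsewhere. The gates $X_j^p,Z_j^p,S_j^p$ are defined likewise. Since $(SH)^3=\omega I$,

$$H_j^p=\omega^{-p}\,S_j^p\,(H_jS_j^pH_j)\,S_j^p .\tag{1}$$

**Definition 1 (Path circuit).** A *monomial* is a matrix indexed by bit strings with at most one nonzero entry in each row and column, each such entry being a power of $\omega$. It is described by classical circuits for its action and that of its adjoint. Its *domain* and *range* index its nonzero columns and rows. It is *total* if it is unitary.

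A *path circuit* $A$ is a formal product of monomials and gates $H_j^p$. Its matrix is $[\![A]\!]$, and its size is the length of its description. It is *plain* if its Hadamard gates are uncontrolled.

Projectors $[p]$ are monomials, so path circuits can initialize and postselect ancillas.

### 2.2 Indistinguishability Obfuscation

Write $\mathcal X\approx_\kappa\mathcal Y$ if no quantum circuit of size $2^\kappa$, with quantum advice, distinguishes the two distributions with advantage above $2^{-\kappa}$. We make the following assumptions for some constants $c,\gamma>0$.

**Assumption 1.** There is a perfectly correct classical obfuscator $\mathsf{iO}$ such that, at security parameter $\lambda$, obfuscations of equivalent classical circuits of equal polynomial size are $\approx_{\lambda^c}$.

**Assumption 2 (LWE).** Let $q=2^{\lceil N^\gamma\rceil}$. There is an efficiently samplable error distribution on $[-N,N]$ such that $(\mathbf A,\mathbf A\Delta+e)\approx_{N^c}(\mathbf A,\beta)$. Here $\mathbf A,\Delta,\beta$ are uniform over $\mathbb Z_q$, and $\mathbf A$ has $N$ columns and any polynomial number of rows.

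We use three standard tools. The first two have subexponential security under Assumption 2.

- *Puncturable pseudorandom functions* (PRFs) [3]. A key punctured at a set of points evaluates the function elsewhere and leaves the values on that set pseudorandom.
- *Injective generators.* Rounding LWE samples [25] gives a keyed pseudorandom generator that at least doubles a $d$-bit seed and is injective except with probability $2^{-d^{\Omega(1)}}$.
- *Lattice trapdoors* [26]. A matrix $\mathbf A$ with $O(N\log q)$ rows, $2^{-N}$-close to uniform, can be sampled with a trapdoor. The trapdoor recovers $y$ from $\mathbf Ay+e$ whenever $\|e\|_\infty\le q/\mathrm{poly}(N)$, for a fixed polynomial.

We write $\mathcal X\approx\mathcal Y$ if, for any desired $\kappa$, parameters polynomial in $\kappa$ and in the sizes involved give $\mathcal X\approx_\kappa\mathcal Y$. This relation survives $2^\ell$ hybrid steps if $\ell$ is fixed before the relevant key lengths. Every obfuscated circuit is padded to the largest size occurring in its hybrids.

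### 2.3 Quantum Path Sums

For a register $a$, let $H_a$ apply $H$ to each of its qubits, and define the path circuit

$$\mathrm{Avg}_aW=[a=0]\,H_a\,W\,H_a\,[a=0].$$

If $W$ only reads $a$, this is the average of its branches. We write $\tfrac12A$ for $\mathrm{Avg}_h([h=0])\cdot A$, where $h$ is a new qubit.

Let $L$ be a monomial on registers $(a,z)$. We call a nonzero entry $(a,z)\to(a',z')$ an *edge* from $z$ to $z'$, with *ports* $a$ and $a'$. The $(z',z)$ entry of $\mathrm{Avg}_aL$ is $2^{-|a|}$ times the sum of the phases of these edges. Thus $\mathrm{Avg}_aL$ is a path sum written as a circuit.

## 3 Quantum Indistinguishability Obfuscation via Complete Circuit Equivalence

### 3.1 Quantum Indistinguishability Obfuscation Scheme

A quantum circuit $C$ uses a fixed finite gate set with efficiently computable entries. It may initialize, measure and discard qubits. Let $\Phi_C$ be its channel, from $n$ qubits to $n$ qubits.

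**Definition 2 (QiO with tolerance $\delta$).** A classical probabilistic algorithm $\mathsf{Obf}$ takes $1^\lambda$, a size bound $1^s$ and a circuit $C$ of size at most $s$. It outputs the description of a circuit $C'$, subject to three conditions.

- *Polynomial expansion.* It runs in time $\mathrm{poly}(\lambda,s)$.
- *Functional equivalence.* If $\Phi_C$ is within $\varepsilon$ of a unitary channel in diamond norm, then $\Phi_{C'}$ is within $O(\sqrt\varepsilon+2^{-\lambda})$ of that channel.
- *Computational indistinguishability.* If $s=\mathrm{poly}(\lambda)$ and $\|\Phi_{C_0}-\Phi_{C_1}\|_\diamond\le\delta$, then polynomial-size quantum circuits distinguish $\mathsf{Obf}(C_0)$ from $\mathsf{Obf}(C_1)$ with negligible advantage.

Tolerance $0$ is iO for exactly equivalent circuits.

**Theorem 1.** *Under Assumptions 1 and 2, QiO exists with tolerance $2^{-\mathrm{poly}(n+\lambda)}$, for a fixed polynomial that does not depend on the circuit size.*

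The main component is an algorithm $\mathsf{Core}$ for plain path circuits, which we now describe. Section 4 derives $\mathsf{Obf}$ from it.

### 3.2 Quantum Specification Based on Networks

**Definition 3 (Network).** A network acts on strings $(v,w)$, where the bits of $v$ are *lanes* and $w$ is a *label*. It is a sequence of monomials $M_0,\dots,M_T$, called *layers*, with matrix

$$M_T\,\mathsf H\,M_{T-1}\cdots\mathsf H\,M_0 .$$

Here $\mathsf H$ applies $H$ to every lane. The copy of $\mathsf H$ between $M_{t-1}$ and $M_t$ is *link $t$*. There are two lanes unless stated otherwise.

Let $\mathcal G$ be the group of lane operators $|v\rangle\mapsto\omega^k(-1)^{\beta\cdot v}|\Lambda v\oplus\alpha\rangle$, with $\Lambda$ invertible over $\mathbb F_2$. It satisfies $\mathsf H\mathcal G\mathsf H=\mathcal G$.

A path circuit $A$ is translated into a network in two stages.

First we defer postselection. Add a *sheet* register, whose value $0$ is *live* and whose other values are *dead*. Let $\Pi$ project onto the live sheet. Give each monomial $M$ of $A$ a private dead sheet, and replace it by the total monomial

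$$M^\sharp=\begin{pmatrix}M&I-MM^\dagger\\ I-M^\dagger M&M^\dagger\end{pmatrix}$$

on the live sheet and that sheet. Restrict each Hadamard gate to the live sheet, and call the result $A^\sharp$. A string that leaves the live sheet never returns, so the live block of $A^\sharp$ is $[\![A]\!]$.

Second, let lane 1 be the first qubit of $A$ and let lane 2 be a new *dummy* qubit. For a $\mathbb Z_4$-valued function $p$ that reads neither qubit $j$ nor the dummy, let $V_j^p$ be the word that swaps $j$ into lane 1, applies $\mathsf HS_1^p\mathsf H$, and swaps back. Following (1), replace each $H_j^p$ in $A^\sharp$ by $\omega^{-p}S_j^pV_j^pS_j^p$. Then set

$$\mathrm{Net}(A)=\mathsf{HH}\;\Pi\;A^\sharp\;(\mathsf{HH})\cdots(\mathsf{HH})\;\Pi\;\mathsf{HH}.$$

Adjacent monomials are multiplied, and an identity layer separates adjacent links. The inner pairs $\mathsf{HH}$ pad the depth to $T$. The depth and the numbers of sheets and spare ancillas are fixed polynomials in the size bound, large enough for Sections 3.3 and 3.4.

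The construction also uses the deterministic encryption of Waters [27]. For independent PRFs $F',F''$, an *encoding* is

$$E(x)=(\alpha,\;F''(\alpha)\oplus x),\qquad \alpha=F'(x).$$

Its inverse recovers $x$ and rejects unless $F'(x)=\alpha$. Inputs to encodings and PRFs are padded injectively to a fixed length and carry a leading $0$.

Let $Y=\mathbb Z_q^N$, identified as a set with $\{0,1\}^\nu$. We write $+$ for addition in $Y$ and $\oplus$ for bitwise addition.

**Definition 4 (Construction of $\mathsf{Core}$).** The input is a plain path circuit $A$ and a size bound.

- **Step 1.** Insert copies of $HH$ and $\omega^{-1}(SH)^3$ until $A$ has exactly $2k\ge2$ Hadamard gates, where $k$ depends only on the size bound. Compute $\mathrm{Net}(\tfrac12A)=(M_0,\dots,M_T)$.
- **Step 2.** Add lanes $\tau_0,\tau_1\in\{0,1\}^\nu$ and label registers $y_0,y_1\in Y$. For each $t$, sample a PRF $F_t$ with values in $Y$, and put $e=t\bmod2$. The layer $\hat M_t$ projects onto $\tau_e=0$, adds $F_t(v,w,\tau_{1-e},y_{1-e})$ to $y_e$, and then applies $M_t$ to $(v,w)$. Links and $\mathcal G$ now refer to all $2+2\nu$ lanes.
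- **Step 3.** For each link $t$, sample an encoding $E_t$ and a PRF $\Gamma_t$ with values in $\mathcal G$. With $\ell$ ranging over the full labels, set
$$R_t=\sum_\ell\Gamma_t(\ell)\otimes|E_t(\ell)\rangle\langle\ell|,\qquad P_t=R_{t+1}\,\hat M_t\,(\mathsf HR_t^\dagger\mathsf H),$$
where $R_0=R_{T+1}=I$. Each $P_t$ is a monomial.
- **Step 4.** Output $\mathsf{iO}$ of one classical circuit that computes every $P_t$ and $P_t^\dagger$ on basis strings.

**Lemma 1 (Evaluation).** *The output of $\mathsf{Core}(A)$ efficiently determines a unitary circuit whose block on zero ancillas is $\tfrac12[\![A]\!]$.*

*Proof.* The masks cancel, since $(\mathsf HR_t^\dagger\mathsf H)\mathsf HR_t=\mathsf H$. Let $\phi_e$ be the state with $\tau_e=0$ and with $\tau_{1-e},y_0,y_1$ in uniform superposition. Shifts preserve a uniform superposition, so $\hat M_t(\psi\otimes\phi_e)=M_t\psi\otimes\phi_e$ for $e=t\bmod2$. A link maps $\phi_e$ to $\phi_{1-e}$. Hence $P_T\mathsf H\cdots\mathsf HP_0$, started on $\phi_0$, applies the matrix of the network.

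The evaluator prepares $\phi_0$, runs this product, and undoes the preparation of the final state $\phi_e$. It implements each $P_t$ by the total monomial $P_t^\sharp$ with a fresh flag qubit. The circuits for $P_t$ and $P_t^\dagger$ let it do so with clean workspace. ∎

### 3.3 Incremental Changes of Path Circuits

We use the following rules in both directions. Each preserves the matrix. Descriptions of predicates and monomials may also be replaced by equivalent ones.

- **(R1)** Replace at most two adjacent monomials by at most two monomials with the same product. The empty product is $I$.
- **(R2)** $H_j^pH_j^{p'}\leftrightarrow H_j^{p\oplus p'}$ and $H_j^0\leftrightarrow I$.
- **(R3)** $H_j^pX_j^f\leftrightarrow Z_j^fH_j^p$, if $f$ implies $p$.
- **(R4)** $MH_j^p\leftrightarrow H_k^{p'}M$, if $M$ maps $\operatorname{supp}p$ onto $\operatorname{supp}p'$ and acts there as $|b\rangle_j|w\rangle\mapsto\varphi(w)|b\rangle_k|\pi(w)\rangle$.
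- **(R5)** $H_j^pH_k^{p'}\leftrightarrow H_k^{p'}H_j^p$, if $j\ne k$ and $p,p'$ read neither qubit.
- **(R6)** $MH_j^p\leftrightarrow M$ if $M$ vanishes on $\operatorname{supp}p$, and $H_j^pM\leftrightarrow M$ if $M^\dagger$ does.

Write $A\sim A'$ if the rules connect $A$ to $A'$ through circuits whose size is bounded by a fixed polynomial in the sizes of $A$ and $A'$. Both circuits may be given polynomially many spare qubits projected onto zero. A chain need not repeat a circuit, so its length is at most $2^{\mathrm{poly}}$.

We record three consequences of the rules.

**Commutation.** A monomial $M$ that does not involve qubit $j$ and preserves $p$ commutes with $H_j^p$. To see this, split $p$ by (R2) according to the domain of $M$, apply (R6) and (R4), and reverse the process for the range. In particular, the projector of an unused ancilla can be copied to any position. We leave these projectors implicit.

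**Control.** If $p$ reads only qubits outside $W$, let $W^p$ control every gate of $W$ on $p$. A controlled rule is again a rule, so $W\sim W'$ implies $W^p\sim W'^p$. Plain circuits under disjoint controls commute gate by gate. For plain $W$, disjoint $p,p'$, and $p$ not reading $a$, it follows that

$$W^pW^{p'}\sim W^{p\vee p'},\qquad [p]W^p\sim[p]W,\qquad \mathrm{Avg}_a(W^p)\sim(\mathrm{Avg}_aW)^p.\tag2$$

For the last relation, the gates $H_a^{\neg p}$ pass through $W^p$ and cancel.

**Port permutations.** If $\sigma$ is a product of controlled flips $X_j^f$ with targets in $a$, then

$$\mathrm{Avg}_a(W\sigma)\sim\mathrm{Avg}_aW\sim\mathrm{Avg}_a(\sigma W).\tag3$$

Indeed, (R5) brings $H_j$ next to the flip, (R2) and (R3) turn the flip into $Z_j^f$, and the projector on qubit $j$ absorbs it. A transposition of two values of $a$, controlled on other registers, is a product of $O(|a|)$ such flips.

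**Lemma 2 (Path-sum form).** *If $A$ is plain with $2k$ Hadamard gates and $|a|=k$, then $\mathrm{Avg}_a([a=0])\cdot A\sim\mathrm{Avg}_yL$ for a monomial $L$ of polynomial size, where $|y|=2k$.*

*Proof.* For a qubit $b$, the word $\zeta_b=[b=0]H_b[b=0]$ represents the scalar $2^{-1/2}$. We have $\mathrm{Avg}_b([b=0])\sim\zeta_b\zeta_b$. The left side therefore contains $2k$ such words. Swapping zero qubits by (R1) and (R4) puts each on its own qubit of $y$, and we move one next to each Hadamard gate $H_j$ of $A$. Now

$$\begin{aligned}\mathrm{Avg}_b(\mathrm{SWAP}_{bj}Z_j^b)&\sim[b=0]\,\mathrm{SWAP}_{bj}X_j^b\,H_b[b=0]\,H_j\\&\sim[b=0]\,X_b^j\,H_b[b=0]\,H_j\;\sim\;\zeta_bH_j.\end{aligned}$$

A qubit in a superscript denotes control on its value. The first step uses (R4), (R3) and (R5). The second is (R1), because both monomials test that the two qubits agree and then clear $b$. The third absorbs the flip as in (3).

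Apply this relation backwards at every $H_j$. Move the Hadamard gates on $y$ to the two ends, and multiply the monomials between them. ∎

**Lemma 3 (Equal path sums).** *If $[\![\mathrm{Avg}_yL_0]\!]=[\![\mathrm{Avg}_yL_1]\!]$, $|y|\ge1$ and $|r|=2$, then $\mathrm{Avg}_{r,y}([r=0]L_0)\sim\mathrm{Avg}_{r,y}([r=0]L_1)$.*

*Proof.* By (3), either end of an edge can be moved to a free port at the same value of $z$.

We next show that two edges from $z$ to $z'$ with opposite phases can be deleted or created. Move them to

$$(\alpha0,z)\to(\alpha0,z'),\qquad(\alpha1,z)\to(\alpha1,z'),$$

where $\alpha0,\alpha1$ are free ports. Let $j$ be the last port qubit, and let $f,f'$ be the indicators of $(\alpha,z)$ and $(\alpha,z')$. The current monomial is $L'Z_j^f$, where $L'$ gives both edges the same phase. By (R2)–(R4),

$$[j=0]\,H_jL'Z_j^fH_j\,[j=0]\;\sim\;[j=0]\,H_j^{\neg f'}L'X_j^fH_j^{\neg f}\,[j=0].$$

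The right projector yields a factor $[\neg f\vee j=0]$, which passes $H_j^{\neg f}$ by (R4). The same holds on the left with $f'$. These two factors turn $L'X_j^f$ into the monomial with both edges deleted. Then (R6) and (R2) restore the uncontrolled gates $H_j$.

Divide the ports into four areas according to $r$. Area 0 holds the remaining edges of $L_0$. Area 1 receives the edges of $L_1$, at their own $y$-ports. Area 2 is an accumulator, and area 3 supplies the ports for cancellation.

The *type* of an edge from $z$ to $z'$ with phase $\pm\omega^e$, $0\le e\le3$, is $(z,z',e)$. The numbers $1,\omega,\omega^2,\omega^3$ are linearly independent over $\mathbb Q$. So $L_0$ and $L_1$ have the same signed count of edges of each type.

Process the types in order. The accumulator stores an integer $m$ as $|m|$ edges of the current type and of sign $\operatorname{sgn}m$, on the first $|m|$ ports of area 2. Add the edges of $L_0$ of this type in order of input port, each by a move or a cancellation. Then emit the edges of $L_1$ of this type by the reverse operations. At all times $m$ is a signed count of some edges of one $L_b$ leaving $z$, so $|m|\le2^{|y|}$. At the end of the type, $m=0$.

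Up to two edges in transit, each intermediate monomial is specified by $L_0$, $L_1$, the position in this order, and $m$. It therefore has a polynomial-size description. Finally, (3) moves area 1 to area 0. ∎

Lemma 2 costs an exponentially small scalar. We can afford this by converting only an exponentially small fraction of the circuit at a time.

**Theorem 2 (Completeness in polynomial size).** *Let $A_0,A_1$ be plain path circuits on the same qubits, each with $2k\ge2$ Hadamard gates. If $[\![A_0]\!]=[\![A_1]\!]$, then $\tfrac12A_0\sim\tfrac12A_1$.*

*Proof.* Let $a$ and $x$ have $k+2$ qubits each. Apply Lemma 2 with $k$ qubits of $a$, and Lemma 3 with the other two. This gives

$$\mathrm{Avg}_a([a=0]A_0)\sim\mathrm{Avg}_a([a=0]A_1).\tag4$$

For $0\le\theta\le2^{k+2}$, define

$$B_\theta=\mathrm{Avg}_{h,x}\big([h=0]\;A_1^{h=0,\,x<\theta}\,A_0^{h=0,\,x\ge\theta}\big).$$

By (2), the first and last of these circuits are $\sim\tfrac12A_0$ and $\sim\tfrac12A_1$. Fix $\theta$ and put $W=A_1^{h=0,\,x<\theta}A_0^{h=0,\,x>\theta}$. Inserting a trivial average over $a$ gives, for $b\in\{0,1\}$,

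$$B_{\theta+b}\sim\mathrm{Avg}_{h,x,a}\big([h=0]\;W\,A_b^{h=0,\,x=\theta}\big).$$

Let $\sigma$ flip $h$ if $x=\theta$ and then, if $h=1$, map $(x,a)$ to $(a,x\oplus\theta)$. It is a product of controlled flips. It sends $(0,\theta,a)$ to $(1,a,0)$ and fixes $(0,x,a)$ for $x\ne\theta$. By (3) we may conjugate the body of the average by $\sigma$. By (R1) and (R4), this only transports the control predicates. Using (2), we obtain

$$B_{\theta+b}\sim\mathrm{Avg}_{h,x}\Big([h=1\vee x\ne\theta]\;W\,\big(\mathrm{Avg}_a([a=0]A_b)\big)^{h=1}\Big).$$

The controlled form of (4) now gives $B_\theta\sim B_{\theta+1}$. The size bound does not depend on $\theta$. ∎

### 3.4 Reduction to Two Network Moves

**Definition 5 (Moves).** Besides replacing the description of a layer by an equivalent one, we allow two moves.

- **Gauge at link $t$.** Let $B$ contain every label in the range of $M_{t-1}$ or the domain of $M_t$. Let $G=\sum_{w\in B}g_w\otimes|\pi(w)\rangle\langle w|$, with $g_w\in\mathcal G$ and $\pi$ injective. Replace $M_{t-1}$ and $M_t$ by $GM_{t-1}$ and $M_t\mathsf HG^\dagger\mathsf H$.
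- **Split at layer $t$,** for $0<t<T$. Suppose that $M_t$ is diagonal and does not depend on lane $j$ on labels satisfying a predicate $p$. Define
$$J|b\rangle_j|w\rangle=\begin{cases}|0\rangle_j|wb\rangle&\text{if }p(w)=1,\\|b\rangle_j|w0\rangle&\text{otherwise.}\end{cases}$$
Replace $M_{t-1}$ and $M_{t+1}$ by $JM_{t-1}$ and $M_{t+1}J^\dagger$. The new middle layer is defined on the labels that $J$ produces, and acts as $M_t$ while ignoring the appended bit.

A split lets a bit travel in the label instead of passing through two cancelling Hadamard gates.

**Lemma 4.** *If $A\sim A'$, then moves connect $\mathrm{Net}(A)$ to $\mathrm{Net}(A')$ through networks of polynomial size.*

*Proof.* **Part 1: removing partial monomials.** We simulate each rule on $A^\sharp$ using (R1)–(R5) for total monomials and one further rule.

- **(R7)** A gate that acts only on dead sheets can be deleted when it is next to either copy of $\Pi$.

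Gates acting on disjoint sets of sheets commute. If one is a monomial, this is (R1) or (R4). For two Hadamard gates, use (R4) with a qubit swap on the sheets of one gate to make the targets equal, and then use (R2). Hence a gate on dead sheets can be deleted whenever no gate between it and one copy of $\Pi$ uses those sheets.

Call a total monomial on the live sheet and some private dead sheets a *dilation* of its live block. Let $U,U'$ be dilations of the same $M$ with disjoint dead sheets. Let $K$ exchange the vectors $U|w\rangle$ and $U'|w\rangle$ for each live $w$ outside the domain of $M$. Then $K$ acts only on these dead sheets, and $KU'$ agrees with $U$ on live inputs. So $U=KU'K'$, where $K'$ also acts only on these dead sheets. Deleting $K$ and $K'$ replaces $U$ by $U'$. By passing through spare sheets, any two dilations of $M$ can be interchanged.

This simulates (R1), since a product of dilations on disjoint dead sheets is a dilation of the product. Rules (R2), (R4) and (R5) apply directly. For (R3), choose dilations that act only on the live sheet.

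For (R6), the monomial $M^\sharp$ carries the live copy of $\operatorname{supp}p$ to its own dead sheet. By (R4), the Hadamard gate passes through $M^\sharp$ onto that sheet, where it is deleted. The other half of (R6) is symmetric.

**Part 2: realizing the remaining rules.** Suppose that diagonal layers $D,D'$ are split by maps $J,J'$. Let $M$ be total, with $J'M=GJ$ for a monomial $G$ on labels that conjugates the split form of $D$ to that of $D'$. Then moves turn $M\,\mathsf HD\mathsf H$ into $\mathsf HD'\mathsf H\,M$: split, apply the gauge $G$ at both links, and undo the split. We use three instances.

(i) Take $D=D'=I$ and split both lanes everywhere. Then $\mathsf{HH}$ commutes with every total monomial. Padding pairs can thus be brought to, or removed from, any position between the copies of $\Pi$. In particular, $V_j^pV_j^{p'}\leftrightarrow V_j^{p+p'}$ and $V_j^0\leftrightarrow I$.

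(ii) Take $D=S_1^p$ and $D'=S_1^{p'}$ for predicates $p,p'$, and split lane 1 where the predicate is false. After composing with qubit swaps, this gives $MV_j^p\leftrightarrow V_k^{p'}M$ for total $M$ as in (R4).

(iii) Take $D=D'=S_1^p$ and split lane 2 everywhere. This lets any label qubit not read by $p$ take the place of the dummy.

In addition, a gauge move passes a lane swap or a label-controlled Pauli operator through a link.

Rule (R4) follows from (ii). Rule (R3) follows by passing the Pauli operator through the links, since $S$ normalizes the Pauli group.

For (R2) with disjoint predicates, commute the diagonal factors by (ii) and merge by (i). For equal predicates, the middle of the word is $V_j^pZ_j^pV_j^p$. Move $Z_j^p$ out and merge to $V_j^{2p}$, which becomes $X_j^p$ by a Pauli gauge and (i). What remains is a monomial with matrix $I$. These two cases imply the general one.

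For (R5), use (ii) to commute the diagonal factors and to put $j$ in lane 1. By (iii) and a lane swap, both $V$ gates can be written with $j,k$ in lanes 1 and 2. Either order then merges to $\mathsf HS_1^pS_2^{p'}\mathsf H$.

For (R7), the layer $\Pi$ absorbs monomials on dead sheets. By (ii), with a swap on dead sheets only, it remains to delete a word $\mathsf HS_1^p\mathsf H$ next to $\Pi$, where $p$ is false on the live sheet. Split the layer $\Pi$ on lane 1; the outer links of $\mathrm{Net}(A)$ make this possible. Now $S_1^p$ is a phase on labels. A gauge move takes it into the layer $\Pi$, which absorbs it. Undo the split and apply (i). ∎

## 4 Security Analysis

### 4.1 Scenario and Adversary-Challenger Game

The challenger obfuscates one of two circuits that satisfy the promise of Definition 2. The adversary receives the entire resulting string and guesses which circuit was used. Adversaries are nonuniform, so we fix the two circuits. The chain of moves between them is advice for the reduction, and the obfuscator never computes it.

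We first prove two classical lemmas. The first collects puncturing arguments of the kind used in [3, 23, 27, 28].

**Lemma 5.** *Let $\mathsf Q$ be a classical circuit that uses a random key only through calls to a subroutine $O$. Then $\mathsf{iO}(\mathsf Q^O)\approx\mathsf{iO}(\mathsf Q^{O'})$ in each of the following cases.*

*(a) $O$ is a group-valued PRF $F$, and $O'(x)=F(x)\varphi(x)$ for a fixed function $\varphi$.*

*(b) $O$ is $F$ restricted to the domain of a fixed partial injection $\pi$, and $O'=F\circ\pi$.*

*(c) $O$ is an encoding $E$ restricted to the domain of $\pi$, and $O'=E\circ\pi$, each together with its inverse.*

*(d) $O$ tests equality with a uniform $u\in\{0,1\}^d$, and $O'$ always rejects. Here the relation is $\approx_{d^{c'}}$ for a constant $c'>0$.*

*Proof.* (a) Change the inputs one at a time in lexicographic order. At each input, puncture the key, hardwire the value, and replace it by a uniform group element. A uniform element is invariant under multiplication. Our groups can be sampled with exponentially small error.

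For (b) and (c), display the leading bit of the input. The map $(0,x)\mapsto(0,\pi(x))$ is the restriction of a product of two involutions. The first exchanges $(0,x)$ with $(1,\pi(x))$, and the second flips the leading bit. An involution can be installed one transposition at a time, in order of the smaller element, and every intermediate map has a small circuit. So it suffices to exchange two inputs $x_0,x_1$.

(b) Puncture at both inputs and replace both values by uniform ones. The resulting distribution is symmetric.

(c) Puncture $F'$ at $x_0,x_1$ and replace its values by uniform $\alpha_0,\alpha_1$. Except with probability $2^{|x|+2-|\alpha|}$, these are distinct and are not values of $F'$ elsewhere. Hardwire the two ciphertexts. The inverse may then reject every other string that begins with some $\alpha_i$ or decodes to some $x_i$. It no longer needs $F''(\alpha_i)$. Puncture $F''$ at both points and make the second halves of the ciphertexts uniform. The distribution is now symmetric in the two ciphertexts.

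The loss in (a)–(c) is $O(2^{|x|})$, and the keys and $|\alpha|$ are chosen after $|x|$.

(d) Replace the test $x=u$ by $\mathrm{PRG}(x)=\mathrm{PRG}(u)$ for an injective generator. Then replace $\mathrm{PRG}(u)$ by a uniform string. Except with probability $2^{-d}$, the test now always rejects. ∎

**Lemma 6 (Hidden claws).** *For a random encoding $E$ and a uniform $\Delta\in Y$, define functions on $\{0,1\}\times Y$ by*

$$f_{\rm claw}(b,y)=E(0,\,y+b\Delta),\qquad f_{\rm inj}(b,y)=E(b,y).$$

*Then $\mathsf{iO}(f_{\rm claw})\approx\mathsf{iO}(f_{\rm inj})$.*

*Proof.* Choose a power of two $q'=q/\mathrm{poly}(N)$ with $q'>N$ such that the lattice trapdoors correct errors up to $q'+N$. For a uniform vector $u$ over $\mathbb Z_q$, put

$$r(b,y)=\lfloor(\mathbf Ay+b\beta+u)/q'\rfloor,$$

using representatives in $[0,q)$ in each coordinate.

If $(\mathbf A\,|\,\beta)$ is sampled with a trapdoor, then $r$ is injective and efficiently invertible. By Lemma 5(c), $\mathsf{iO}(f_{\rm inj})\approx\mathsf{iO}(E\circ r)$. The latter circuit contains no trapdoor. We may therefore make $(\mathbf A\,|\,\beta)$ uniform, switch to $\beta=\mathbf A\Delta+e$ by LWE, and then sample $\mathbf A$ with a trapdoor.

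Put $x=y+b\Delta$ and $\pi(b',x)=\lfloor(\mathbf Ax+b'e+u)/q'\rfloor$. Let $\chi(x)$ indicate that $\pi(0,x)\ne\pi(1,x)$. Then $r(b,y)=\pi(b\chi(x),x)$. On pairs with $b'\le\chi(x)$, the map $\pi$ is injective and efficiently invertible. By Lemma 5(c), we may replace $E\circ r$ by $E(b\chi(x),x)$.

Now $\chi(x)=1$ exactly when, for some $i$, adding $e_i$ to $(\mathbf Ax+u)_i$ crosses a rounding boundary. This can be decided by comparing each $u_i\bmod q'$ with at most $N$ values that do not depend on $u$. Apply Lemma 5(d) to each coordinate, with $d=\log_2q'=N^{\Omega(1)}$. This replaces $\chi$ by $0$ and leaves $f_{\rm claw}$. ∎

### 4.2 Security Analysis of the Scheme

For a two-lane network $\mathcal N$, let $\hat{\mathcal N}$ be the result of Step 2. For any network with $2+2\nu$ lanes, let $\mathsf{Lock}$ denote Steps 3 and 4.

**Lemma 7.** *The output of $\mathsf{Lock}$ changes only up to $\approx$ under the following operations.*

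*(a) A gauge move.*

*(b) Setting an interior layer $t$ to zero on a set $B$ of labels. Here the layer must commute with the projector onto $B$, and $B$ must avoid the range of layer $t-1$ and the domain of layer $t+1$.*

*Proof.* (a) In the programs $P_{t-1}$ and $P_t$, the move replaces $R_t$ by $R_tG$ on the labels in use. Thus $E_t$ becomes $E_t\circ\pi$, and $\Gamma_t(\ell)$ becomes $\Gamma_t(\pi(\ell))g_\ell$. Apply Lemma 5(a)–(c).

(b) Use (a) at both adjacent links to append a random marker $u$ to the labels in $B$ and a zero marker to all others. The neighboring layers do not depend on $u$. Layer $t$ only tests its input marker against $u$ and copies that marker to its output. By Lemma 5(d), the test may always reject. Then remove the zero markers by (a). ∎

**Lemma 8.** *If $\mathcal N$ and $\mathcal N'$ differ by one move, then $\mathsf{Lock}(\hat{\mathcal N})\approx\mathsf{Lock}(\hat{\mathcal N}')$.*

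*Proof.* A change of description is covered by Assumption 1. A gauge move on $\mathcal N$ is a gauge move on $\hat{\mathcal N}$ together with a reindexing of $F_t$, so Lemmas 7(a) and 5(b) apply.

Consider a split at layer $t$, with predicate $p$, and let $b$ be the bit in the lane being split. Put $e=(t-1)\bmod2$. Write $(\tau,y)$ for $(\tau_e,y_e)$ and $(\tau',y')$ for the other pair. Layers $t-1$ and $t+1$ project onto $\tau=0$ and shift $y$. Layer $t$ projects onto $\tau'=0$, shifts $y'$, and changes no other register.

Given a circuit $f$ on $\{0,1\}\times Y$, define a monomial $C_f$. It is the identity when $p(w)=0$. When $p(w)=1$, it is defined on $\tau=0$ by

$$C_f:\ |b,\tau=0\rangle\,|w,y\rangle\longmapsto|b,\tau=y\rangle\,|w,f(b,y)\rangle .$$

Its adjoint, on $|b,\tau\rangle|w,\eta\rangle$, checks that $f(b,\tau)=\eta$ and reads $y$ from $\tau$. Neither direction inverts $f$.

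Define $\mathcal N_f$ from $\hat{\mathcal N}$ by using $C_f\hat M_{t-1}$ and $\hat M_{t+1}C_f^\dagger$ as layers $t-1$ and $t+1$. When $p(w)=1$, its layer $t$ accepts every string $\eta$ of the output length of $f$ in place of $y$, and shifts $y'$ by $F_t(v,w,\tau,\eta)$. We apply $\mathsf{Lock}$ to each of the following hybrids.

**Hybrid 0** is $\hat{\mathcal N}$. Sample $E$ and $\Delta$ as in Lemma 6, independently of all other keys.

**Hybrid 1.** Let $U$ add $p(w)b\Delta$ to $y$. Use $U\hat M_{t-1}$ and $\hat M_{t+1}U^\dagger$ as layers $t-1$ and $t+1$. This adds fixed functions of their inputs to $F_{t-1}$ and $F_{t+1}$, so Lemma 5(a) applies.

**Hybrid 2.** Define a gauge $G$ that is trivial when $p(w)=0$. When $p(w)=1$ and the register $y$ holds $x$, it replaces $x$ by $\eta=E(0,x)$ and acts on the lanes by

$$\tau\longmapsto\tau\oplus x\oplus b\,\delta_x,\qquad\delta_x=x\oplus(x-\Delta).$$

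For a fixed label, this map is affine over $\mathbb F_2$. It sends $\tau=0$ to $x-b\Delta$. Hence $GU=C_{f_{\rm claw}}$ on $\tau=0$. Apply the gauge $G$ at link $t$ and the gauge $\mathsf HG\mathsf H$ at link $t+1$, using Lemma 7(a). Layers $t\pm1$ become those of $\mathcal N_{f_{\rm claw}}$.

Layer $t$ is conjugated by $\mathsf HG\mathsf H$. On $p(w)=1$, this operator relabels $x$ as $\eta$, multiplies by $(-1)^{x\cdot\tau}$, and maps $b$ to $b\oplus(\delta_x\cdot\tau)$. The phases cancel because layer $t$ changes only $y'$. By the hypothesis of the split, $M_t$ does not depend on $b$ on these labels. So, apart from the relabeling, conjugation only reindexes the input of $F_t$. Lemma 5(b) removes this reindexing.

**Hybrid 3** is $\mathcal N_f$ with $f=\mathsf{iO}(f_{\rm claw})$. Functionally, it differs from Hybrid 2 only in that layer $t$ also accepts strings $\eta$ outside the range of $f$. These labels can be recognized using $E^{-1}$, and the neighboring layers do not use them. Lemma 7(b) and Assumption 1 apply.

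**Hybrid 4** is $\mathcal N_f$ with $f=\mathsf{iO}(f_{\rm inj})$. The network depends on $E$ and $\Delta$ only through $f$, so Lemma 6 applies.

**Hybrid 5** is $\hat{\mathcal N}'$. We work backwards from it. After reindexing $F_{t+1}$, its layers $t-1$ and $t+1$ are $J\hat M_{t-1}$ and $\hat M_{t+1}J^\dagger$. Define a gauge $G'$ as follows. When $p(w)=0$, it removes the appended zero. When $p(w)=1$, it replaces the label part $(wb,y)$ by $(w,E(b,y))$, and XORs $b$ into the split lane and $y$ into $\tau$. Then $G'J=C_{f_{\rm inj}}$ on $\tau=0$.

Apply $G'$ at link $t$ and $\mathsf HG'\mathsf H$ at link $t+1$. The latter is diagonal on the lanes, so its phases cancel around layer $t$. Reindex $F_t$ by Lemma 5(b), and admit the strings outside the range of $f_{\rm inj}$ by Lemma 7(b). The result is functionally Hybrid 4. ∎

**Theorem 3.** *If plain path circuits $A_0,A_1$ on the same qubits satisfy $[\![A_0]\!]=[\![A_1]\!]$, then $\mathsf{Core}(A_0)\approx\mathsf{Core}(A_1)$ for any common size bound $s$.*

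*Proof.* By Theorem 2 and Lemma 4, the two networks are joined by at most $2^\ell$ moves through networks of size at most $\ell$, where $\ell=\mathrm{poly}(s)$. Apply Lemma 8 to each move.

It remains to check that the parameters are not circular. The bound $\ell$ involves no cryptographic parameter. To obtain $\approx_\kappa$, we require closeness at level $\kappa+\ell+O(1)$ in each hybrid, and we choose in order:

1. the dimension $N$, then the encoding and obfuscation of Lemma 6;
2. the marker length, and hence the lengths of all labels;
3. the keys of $F_t,\Gamma_t,E_t$, whose input lengths are now fixed;
4. the padding and the security parameter of the outer obfuscation.

Each choice is polynomial in the preceding ones. Each exponential loss in Lemma 5(a)–(c) is paid for by keys chosen after the corresponding input length. ∎

**Proof of Theorem 1.** *Construction.* Let $V$ be an isometry that purifies $C$. Add a second $n$-qubit register, and let SWAP exchange it with the output register. Define

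$$K(C)=V^\dagger\,\mathrm{SWAP}\,V=(\Phi_C^*\otimes\mathrm{id})(\mathrm{SWAP}).$$

This operator depends only on the channel, and $\|K(C_0)-K(C_1)\|\le\|\Phi_{C_0}-\Phi_{C_1}\|_\diamond$. For the channel of a unitary $U$, it is the unitary $K_U:\psi\otimes\phi\mapsto U^\dagger\phi\otimes U\psi$.

Put $\kappa=4n+\lambda$, $d=\lceil(2\kappa)^{1/c'}\rceil$ with $c'\le1$ as in Lemma 5(d), and $\delta=2^{-d-3}$. The gates $H$ and controlled-$S$ are universal up to phase, with polylogarithmic approximation overhead [29]. Compile $V$ over these gates; the phase cancels in $K(C)$. This gives a plain path circuit $A$ whose matrix, with ancillas projected onto zero, is a contraction $\tilde K$ within $\delta$ of $K(C)$. Its number of Hadamard gates is even, so its entries lie in $\mathbb Z[\tfrac12,i]$.

The obfuscator runs $\mathsf{Core}(\tfrac18A)$ at level $\kappa$, with a size bound and width that cover the circuits below. By Lemma 1, this yields a unitary with block $\tilde K/16$. A one-qubit rotation, approximated to within $2^{-2\lambda}$, reduces the block to $\tilde K\sin(\pi/54)$.

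Oblivious amplitude amplification with 27 calls maps each singular value $\sin\vartheta$ to $\sin27\vartheta$ [30]. It therefore applies to the singular values of $\tilde K$ a fixed odd polynomial with value $1$ at $1$. The circuit $C'$ runs this procedure on $\psi\otimes|+\rangle^{\otimes n}$ and outputs the second register.

*Correctness.* The amplified block is a fixed polynomial in $\tilde K$ and $\tilde K^\dagger$, and it equals $K_U$ when $\tilde K=K_U$. So it is within $O(\varepsilon+2^{-2\lambda})$ of $K_U$. The channel error is $O(\sqrt\varepsilon+2^{-\lambda})$.

*Indistinguishability.* The matrices $\tilde K_0,\tilde K_1$ differ by at most $3\delta\le2^{-d-1}$ in each entry. Order the $2^{4n}$ entries column by column. Let $K^{(\theta)}$ take the first $\theta$ entries from $\tilde K_1$ and the rest from $\tilde K_0$. It is a sum of four matrices $[p]\tilde K_b[p']$: the completed columns, the untouched columns, and the two parts of the current column. Thus $K^{(\theta)}/8$ is an average over three qubits, with four branches equal to zero. By (1), it has a plain circuit of polynomial size.

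Write $K^{(\theta+1)}-K^{(\theta)}=\xi|z'\rangle\langle z|$. Since $|2^d\xi|\le\tfrac12$, we have $2^d\xi=(m+im')/2^\ell$ for integers with $|m|+|m'|\le2^\ell$ and polynomial $\ell$. So $2^d\xi$ is the average of a function $g:\{0,1\}^\ell\to\{0,\pm1,\pm i\}$ defined by two thresholds. For a uniform $u\in\{0,1\}^d$, put the circuit

$$\mathrm{Avg}_{r,a}\big([r=u]\;g(a)\;|z'\rangle\langle z|\big)$$

in a fifth branch, where $|r|=d$ and $|a|=\ell$.

For every $u$, the whole circuit now has matrix $K^{(\theta+1)}/8$. If the test $r=u$ is replaced by rejection, it has matrix $K^{(\theta)}/8$. The construction uses monomials only as subroutines, so the classical circuit in Step 4 depends on $u$ only through this test. By Lemma 5(d), the two outputs of $\mathsf{Core}$ are $\approx_\kappa$. Theorem 3 lets us change between circuits with the same matrix. The total advantage is $O(2^{4n}2^{-\kappa})=O(2^{-\lambda})$. ∎

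**Corollary 1 (Quantum implementations of classical functions).** *Make Assumptions 1 and 2. Consider pairs $(\rho,C)$, with $\rho$ given by a preparation circuit, such that $\Pr[C(\rho,x)=f(x)]\ge2/3$ for all $x$. There is a classical obfuscator whose output computes $f$ with negligible error. Under a common polynomial size bound, any two implementations of the same $f$ have indistinguishable obfuscations.*

*Proof.* Run many copies coherently, using $x$ only as a control. XOR the majority answer into a target register, and uncompute. With polynomially many copies, the channel is within $\delta/2$ of that of $|x,y\rangle\mapsto|x,y\oplus f(x)\rangle$. The tolerance $\delta$ does not depend on the number of copies. Apply Theorem 1. ∎

**Corollary 2 (Witness encryption for QMA).** *Under Assumptions 1 and 2, a classical algorithm can encrypt a bit under a QMA instance. For a yes-instance, one copy of a suitable witness decrypts it. For a no-instance, the bit is computationally hidden.*

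*Proof.* The verifier's error can be reduced to $2^{-\mathrm{poly}}$, for any polynomial, without lengthening the witness [31]. Let $C_m$ run this verifier coherently, XOR $m$ into a target qubit on acceptance, and uncompute. The ciphertext is $\mathsf{Obf}(C_m)$. For a no-instance and small enough error, both channels are within $\delta/2$ of the identity, so Theorem 1 gives security.

For a yes-instance, let $\psi$ be accepted with overwhelming probability. The circuit $C_m$ fixes $|+\rangle^{\otimes n}$ with clean ancillas. Hence, up to negligible error, $\tilde K$ maps $|\psi,0\rangle\otimes|+\rangle^{\otimes n}$ to $|+\rangle^{\otimes n}\otimes|\psi,m\rangle$. Since $\tilde K$ is a contraction, $\tilde K^\dagger\tilde K$ fixes this input up to negligible error. The amplified block therefore acts on it in the same way as $\tilde K$, and the output reveals $m$. ∎

## 5 Performance Analysis

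**Cost.** Obfuscation takes classical time $\mathrm{poly}(\lambda,s)$. The output can be copied and reused, and the evaluator keeps no quantum state between uses. One evaluation makes 27 passes through the network, with $O(T)$ coherent calls to the obfuscated classical circuit in each pass. The polynomials are large, so this is a feasibility result.

**Security loss.** The reduction is nonuniform and loses a factor exponential in the circuit and label sizes. Subexponential hardness absorbs this factor. The result is consistent with the barrier of [15], which concerns a restricted class of efficient black-box reductions to falsifiable assumptions. Assumption 1 has candidate instantiations, but it is not known to follow from LWE.

**Scope.** The oracle constructions [9, 10, 12, 13] have features that we do not obtain. We do not obfuscate general non-unitary channels, or auxiliary states that come without a preparation circuit. For unitaries, we require equal channels or distance $2^{-\mathrm{poly}(n+\lambda)}$, whereas [13, 14] allow any negligible distance. Error reduction removes this last restriction in Corollaries 1 and 2.

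## 6 Conclusion

Incremental changes connect all equivalent quantum circuits, provided that the chain may be long and only the intermediate circuits must stay small. Classical iO and LWE hide each change. Together these facts give plain-model obfuscation of unitary and pseudo-deterministic quantum computation by a classical algorithm. It remains open to treat general channels, unknown auxiliary states and negligibly close unitaries, and to remove the LWE assumption.
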